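# Dimension-free bounds for tangent cones and reduction numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rossi, Trung and Valla bounded the regularity of the tangent cone of a local ring in terms of its dimension and an extended degree. We replace the dimension by dim − depth, in every characteristic. In particular, the tangent cones of all Cohen–Macaulay local rings of a given multiplicity have only finitely many Betti tables. In equal characteristic zero we prove Rossi's conjectured bound on reduction numbers in all dimensions, and the Eisenbud–Goto inequality for the reduction numbers of projective varieties. We also show that the largest regularity of the tangent cone of a Cohen–Macaulay ring of dimension $d$ and multiplicity at most $e$, for $e\ge d^2$, is $e^{2^{\Theta(d)}}$.

## 1. Introduction

Throughout, $(A,\mathfrak m,k)$ is a Noetherian local ring of dimension $d$ with infinite residue field. Its tangent cone is $G=\operatorname{gr}_{\mathfrak m}A$, its multiplicity is $e$, and its embedding codimension is $h=\operatorname{edim}A-d$. The Betti table of $G$ is taken over $\operatorname{Sym}(\mathfrak m/\mathfrak m^2)$.

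An *extended degree* [DGV, RTV] is a numerical function $D$ on finitely generated $A$-modules such that:

- $D(M)=D(M/H^0_{\mathfrak m}M)+\ell(H^0_{\mathfrak m}M)$;
- $D(M/xM)\le D(M)$ for generic $x\in\mathfrak m$;
- $D(M)=e(M)$ if $M$ is Cohen–Macaulay.

Here "generic" means that the class of $x$ lies in a nonempty Zariski-open subset of $\mathfrak m/\mathfrak m^2$. The basic example is Vasconcelos's homological degree $\operatorname{hdeg}$.

### Tangent cones

Srinivas and Trivedi [ST] proved that Cohen–Macaulay local rings of given dimension and multiplicity have finitely many Hilbert functions. Rossi, Trung and Valla [RTV] extended this to local rings of given dimension and extended degree, by bounding $\operatorname{reg}G$ by roughly $D(A)^{3(d-1)!}$.

For graded algebras, dimension-free bounds are known. One has $\operatorname{reg}<D$ [DGV], and the regularity of a homogeneous prime over an algebraically closed field is bounded in terms of its degree [CCMPV]. The local finiteness theorem [DRV, Theorem 5.4] requires $G$ to be reduced. Our first result assumes nothing about $G$ or the characteristic.

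**Theorem A.** *Fix $q$ and $c$. As $A$ ranges over all local rings with $\dim A-\operatorname{depth}A\le c$ and $D(A)\le q$ for some extended degree, only finitely many graded Betti tables of $G$ occur. Moreover:*

1. *Cohen–Macaulay local rings of multiplicity $e$, of all dimensions, have finitely many $h$-polynomials. For these rings $\operatorname{reg}G$ and $d-\operatorname{depth}G$ are bounded in terms of $e$ alone.*
2. *For arbitrary $A$, $\operatorname{reg}G$ is bounded in terms of $\operatorname{hdeg}A$ alone.*

### Reduction numbers

If $J$ is a reduction of $I$, let $r_J(I)$ be the least $r$ with $I^{r+1}=JI^r$. Rossi [R, Corollary 1.5] proved
$$r_J(I)\le e_1(I)-e_0(I)+\ell(A/I)+1 \tag{1}$$
for $\mathfrak m$-primary ideals in Cohen–Macaulay rings of dimension at most two. The assertion that (1) holds in all dimensions is known as Rossi's conjecture.

It is known when $\operatorname{depth}\operatorname{gr}_IA\ge d-2$ [RV3, Theorem 4.3] and in some other special cases. Already in dimension three, the general bounds of this type have error terms involving $e_2$ and $e_3$. See [MS, SY] for these results and the history.

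**Theorem B.** *Let $A$ be Cohen–Macaulay of dimension $d\ge1$, let $I$ be $\mathfrak m$-primary, and put $s=e_1(I)-e_0(I)+\ell(A/I)$. If $A$ contains a field of characteristic $0$ or of characteristic greater than $s$, then (1) holds for every minimal reduction $J$ of $I$.*

For a standard graded domain $R$ over an algebraically closed field, Eisenbud and Goto conjectured that $\operatorname{reg}R\le\deg R-\operatorname{codim}R$. This is false [MP]. Since $r_J(R_+)\le\operatorname{reg}R$, one can still ask for the same inequality for reduction numbers. Hoa and Stückrad [HS] proved it for simplicial toric rings. Vasconcelos [V] proved the general bound $\deg R-1$ in characteristic zero.

**Theorem C.** *Let $R$ be a standard graded domain of positive dimension over an algebraically closed field $k$. Let $e=\deg R$ and $h=\dim_kR_1-\dim R$. If $\operatorname{char}k=0$ or $\operatorname{char}k\ge e-h$, then*
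$$r_J(R_+)\le e-h$$
*for every ideal $J$ generated by a linear system of parameters.*

### Refinement and sharpness

Combining the methods, we can replace the multiplicity by the sectional genus.

**Theorem D.** *Let $A$ be Cohen–Macaulay of dimension $d\ge 1$, containing a field, and put $g=e_1(\mathfrak m)-e+1$. Then $\operatorname{reg}G$ and $d-\operatorname{depth}G$ are bounded in terms of $g$ alone. The $h$-polynomial of $A$ differs from $1+(e-1)z$ by a member of a finite set depending only on $g$.*

We also determine the growth of the regularity with the dimension. The factorial in the exponent of [RTV] can be replaced by an exponential, and by nothing subexponential.

**Theorem E.**

1. *If $d\ge1$, then $\operatorname{reg}G<\big(2D(A)^3\big)^{2^{d-1}}$.*
2. *There is $\gamma>0$ such that, for all large $d$ and all $e\ge d^2$, some Cohen–Macaulay local ring of dimension $d$ and multiplicity at most $e$ has $\operatorname{reg}G\ge e^{2^{\gamma d}}$.*

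For Cohen–Macaulay $A$, Sally proved that $\operatorname{depth}G=d$ if $e=h+1$. She conjectured that $\operatorname{depth}G\ge d-1$ if $e=h+2$, and this was proved in [RV1, W]. The next case, $e=h+3$, is studied in [RV2] under a restriction on the type. We show that without such a restriction the depth can be zero. In particular, $g$ cannot be replaced by $e-h$ in Theorem D.

**Theorem F.** *For every $d\ge2$ there is a Cohen–Macaulay local ring of dimension $d$ with $e=h+3$ and $\operatorname{depth}G=0$.*

We do not settle (1) in mixed characteristic, nor (1) and Theorem C in small positive characteristic. The bounds in Theorems A and D rest on the Ananyan–Hochster theorem, and we do not make them explicit.

## 2. Reduction numbers

Vasconcelos [V] bounds reduction numbers by applying Cayley–Hamilton to multiplication by a linear form. We apply it to a direct summand that need not be stable under multiplication.

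**Lemma 2.1.** *Let $P=k[X_1,\dots,X_d]$ be standard graded, and let $R=\bigoplus_{n\ge0}R_n$ be a commutative graded $P$-algebra. Suppose $R=F\oplus N$ as graded $P$-modules, where $N$ is finitely generated and torsion-free of rank $s$, and $F_n\subseteq P_+R$ for $n\ge2$. Then*
$$y^sR_2\subseteq P_+R\quad\text{for all }y\in R_1 .$$
*If $s!\ne0$ in $k$, then $R_1^sR_2\subseteq P_+R$.*

*Proof.* If $s=0$, then $N=0$ and there is nothing to prove. Otherwise let $\pi:R\to N$ be the projection, and define
$$K:N\to N,\qquad K(\sigma)=\pi(y\sigma).$$
This map is $P$-linear of degree one. Let $T^s+a_1T^{s-1}+\dots+a_s$ be its characteristic polynomial on $N\otimes_P\operatorname{Frac}P$.

Since $K$ preserves the finitely generated module $N$, its eigenvalues are integral over $P$. As $P$ is normal, $a_i\in P$. Computing in a homogeneous basis shows that $a_i$ is homogeneous of degree $i$. Since $N$ is torsion-free, Cayley–Hamilton gives $K^sN\subseteq P_+N$.

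For $\sigma\in N_n$ with $n\ge2$ we have $y\sigma-K\sigma\in F_{n+1}\subseteq P_+R$. As $P_+R$ is an ideal, induction gives
$$y^j\sigma\equiv K^j\sigma \pmod{P_+R}\qquad(j\ge0).$$
Hence $y^sN_2\subseteq P_+R$. Together with $F_2\subseteq P_+R$, this proves the first assertion. The second follows from
$$s!\,y_1\cdots y_s=\sum_{U\subseteq\{1,\dots,s\}}(-1)^{s-|U|}\Big(\sum_{i\in U}y_i\Big)^s.\qquad\square$$

### Proof of Theorem B

The point is that Vasconcelos's Sally module $\bigoplus I^n/J^{n-1}I$ is a direct summand of the Rees algebra over a polynomial ring.

We may assume that $A$ is complete. Choose a coefficient field $k$, write $J=(x_1,\dots,x_d)$, and put $e_0=e_0(I)$ and $\lambda=\ell(A/I)$. Since $A$ is Cohen–Macaulay, it is free of rank $e_0$ over $k[[x_1,\dots,x_d]]$. Choose a basis $v_1,\dots,v_{e_0}$ such that $v_1,\dots,v_\lambda$ lift a $k$-basis of $A/I$ and the remaining $v_i$ lift a $k$-basis of $I/J$.

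Give the first $\lambda$ basis elements degree $0$, and give the others and the $x_j$ degree $1$. Then $\Omega=\bigoplus_ik[x]v_i$ is a graded free $k[x]$-module, and $A=\prod_n\Omega_n$. By the choice of basis, $I=\prod_{j\ge1}\Omega_j$. Therefore
$$J^{n-1}I=\prod_{j\ge n}\Omega_j\qquad(n\ge1).$$

Let $R=\bigoplus_n I^nt^n$, made into a $P$-algebra by $X_i\mapsto x_it$. Put
$$F_n=\Big(\prod_{j\ge n}\Omega_j\Big)t^n,\qquad N_n=\Big(I^n\cap\bigoplus_{j<n}\Omega_j\Big)t^n .$$
Since $F_n\subseteq R_n$, we have $R_n=F_n\oplus N_n$. Since $x_i\Omega_j\subseteq\Omega_{j+1}$, both $F$ and $N$ are $P$-submodules. Also $(P_+R)_n=JI^{n-1}t^n$ for $n\ge1$, and this contains $F_n$ for $n\ge2$.

Taking components gives a graded $P$-linear embedding
$$N\hookrightarrow\bigoplus_{j\ge1}\Omega(-j), \tag{2}$$
so $N$ is torsion-free. We have $N_0=N_1=0$ and
$$(N/P_+N)_n\cong I^n/JI^{n-1}\qquad(n\ge2), \tag{3}$$
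so $N$ is finitely generated. Finally,
$$\ell(A/J^nI)=e_0\binom{n+d}{d}-(e_0-\lambda)\binom{n+d-1}{d-1}.$$
Thus for large $n$,
$$\dim_kN_{n+1}=\ell(A/J^nI)-\ell(A/I^{n+1})=s\binom{n+d-1}{d-1}+\text{lower terms}.$$
So $N$ has rank $s$. None of this uses the characteristic of $k$.

When $s!\neq0$ in $k$, Lemma 2.1 gives $I^{s+2}=JI^{s+1}$. $\square$

### Proof of Theorem C

Write $J=(x_1,\dots,x_d)$ and $P=k[x_1,\dots,x_d]\subseteq R$.

**Claim.** *If $f\in R$ is homogeneous of degree at most one and*
$$(x_1\cdots x_d)^tf\in(x_1^{t+1},\dots,x_d^{t+1})R \tag{4}$$
*for some $t$, then $f\in P_1$.*

In positive characteristic we use [HH, Theorem 5.15]. It provides an $\mathbb N$-graded integral extension domain $R^{+\mathrm{gr}}$ of $R$ on which every homogeneous system of parameters of $R$ is a regular sequence. Hence (4) implies $f\in JR^{+\mathrm{gr}}$. The degree-zero part of $R^{+\mathrm{gr}}$ is algebraic over $k$, so it equals $k$. Comparing degrees gives $f\in P_1$.

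In characteristic zero, suppose (4) holds with $f\notin P_1$. Descend $R$, the $x_i$, $f$ and the relation (4) to a finitely generated $\mathbb Z$-subalgebra of $k$. After inverting one element, every geometric fibre is a standard graded domain of dimension $d$ in which the $x_i$ are parameters and $f$ is not in their span. This follows from generic freeness and the constructibility of geometric integrality [EGA, 9.7.7]. A geometric fibre over a closed point contradicts the previous paragraph. This proves the claim.

Extend $x_1,\dots,x_d$ to a basis of $R_1$ by $y_1,\dots,y_h$. The class $[f/(x_1\cdots x_d)]\in H^d_{P_+}(R)$ vanishes exactly when (4) holds for some $t$. So the class of $1$ is nonzero, and the classes of $y_1,\dots,y_h$ are linearly independent.

Graded local duality gives a perfect pairing
$$\operatorname{Hom}_P(R,P)_{-j}\times H^d_{P_+}(R)_{j-d}\to k,$$
under which $(\varphi,[f/(x_1\cdots x_d)])\mapsto\varphi(f)$ for $f\in R_j$. Hence there are $P$-linear maps $\varphi_0,\dots,\varphi_h:R\to P$, of degrees $0,-1,\dots,-1$, with $\varphi_0(1)=1$ and $\varphi_i(y_j)=\delta_{ij}$ for $i,j\ge1$. By degree, $\varphi_i(1)=0$ for $i\ge1$.

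The matrix of these maps on $1,y_1,\dots,y_h$ is unitriangular. So $F=P\oplus Py_1\oplus\dots\oplus Py_h$ is a graded direct summand of $R$. Its complement is torsion-free of rank $e-h-1$. Lemma 2.1 gives $R_{e-h+1}\subseteq J$, as required. $\square$

## 3. The upper bound in fixed dimension

We prove Theorem E(1). We follow the induction of [RTV], but we estimate Ratliff–Rush closures instead of the whole Hilbert polynomial. Put
$$\widetilde{\mathfrak m^n}=\bigcup_j(\mathfrak m^{n+j}:\mathfrak m^j),\qquad T_n(A)=\widetilde{\mathfrak m^n}/\mathfrak m^n,\qquad\tau_n(A)=\ell(T_n(A)).$$
Call a positive integer $b$ a *bound for $A$* if
$$\operatorname{reg}G<b,\qquad\tau_n(A)\le b\ \text{ for all }n,\qquad\tau_n(A)\le\ell(H^0_{\mathfrak m}A)\ \text{ for }n\ge b.$$
Any larger integer is then also a bound.

Define $b_1(q)=q^2$ and $b_d(q)=2q\,b_{d-1}(q)^2$, so that $2q\,b_d(q)=(2q^3)^{2^{d-1}}$. We show by induction on $d$ that $b_d(q)$ is a bound for $A$ whenever $D(A)\le q$.

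**Reduction to positive depth.** Let $A'=A/H^0_{\mathfrak m}A$ and $l=\ell(H^0_{\mathfrak m}A)$. By [RTV, Proposition 3.1], $\operatorname{reg}G\le\operatorname{reg}\operatorname{gr}A'+l$. The kernel of $T_n(A)\to T_n(A')$ has length at most $l$. So if $b$ is a bound for $A'$, then $b+l$ is a bound for $A$. Since $D(A')\le q-l$ and $b_d(q-l)+l\le b_d(q)$, we may assume $\operatorname{depth}A>0$.

Take a generic $x\in\mathfrak m$ and put $B=A/xA$. Then $x$ is a superficial nonzerodivisor, so $(\mathfrak m^{n+1}:x)=\mathfrak m^n$ for large $n$. It follows that $\widetilde{\mathfrak m^n}=\bigcup_j(\mathfrak m^{n+j}:x^j)$. Hence $T_n(A)=0$ for large $n$, and $(\widetilde{\mathfrak m^{n+1}}:x)=\widetilde{\mathfrak m^n}$ for all $n$. This gives the standard exact sequence
$$0\to(\mathfrak m^{n+1}:x)/\mathfrak m^n\to T_n(A)\xrightarrow{x}T_{n+1}(A)\to T_{n+1}(B). \tag{5}$$
In particular,
$$\tau_n(A)\le\sum_{j=1}^n\tau_j(B). \tag{6}$$
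Write $H_G$ and $p_G$ for the Hilbert function and polynomial of $G$. Counting lengths for $x:A/\mathfrak m^n\to A/\mathfrak m^{n+1}$ gives
$$\ell\big((\mathfrak m^{n+1}:x)/\mathfrak m^n\big)=\ell(B/\mathfrak m^{n+1}B)-H_G(n). \tag{7}$$

**The case $d=1$.** Here $A$ is Cohen–Macaulay, $\ell(B)=e$, and $\operatorname{reg}G\le e-1$ by [RTV, Theorem 3.3]. So (7) vanishes for $n\ge e$. By (5), $T_n(A)=0$ for $n\ge e$. For $n<e$ we have $\tau_n(A)\le\ell(A/\mathfrak m^n)\le ne$. Thus $e^2$ is a bound.

**The case $d\ge2$.** By induction, $b=b_{d-1}(q)$ is a bound for $B$. Mumford's theorem, in the form of [RTV, Theorem 1.4, Lemma 2.2, Proposition 3.2], gives
$$\operatorname{reg}G\le b-1+p_G(b-1)-H_G(b-1)+\dim_kH^0_{G_+}(G)_{b-1}.$$
By [RTV, Lemma 2.3], the right side of (7) equals $p_G(n)-H_G(n)$ for $n\ge b-1$. Also $H^0_{G_+}(G)_{b-1}\subseteq T_b(A)$. By (5) and (6),
$$\operatorname{reg}G\le b-1+\tau_{b-1}(A)+\tau_b(A)\le2b^2-1 .$$
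Thus (7) vanishes for $n\ge2b^2$, and (5) gives $T_n(A)=0$ for these $n$.

For $n<2b^2$, use (6) and $\ell(H^0_{\mathfrak m}B)\le q-1$ to get
$$\tau_n(A)\le b^2+2b^2(q-1)\le2qb^2 .$$
So $2qb^2=b_d(q)$ is a bound for $A$. $\square$

## 4. Removing the dimension

Let $M$ be a finitely generated graded module over a standard graded polynomial ring. Say that $M$ has *size at most $b$* if $\sum_{i,j}\beta_{ij}(M)\le b$ and $\beta_{ij}(M)=0$ for $|j|>b$. Then $\operatorname{pd}M\le b$, and there are finitely many possibilities for the Betti table of $M$.

**Lemma 4.1.** *The kernel, image and cokernel of a degree-zero map between modules of size at most $b$ have size bounded in terms of $b$, independently of the field and of the number of variables.*

*Proof.* We may assume that the field is algebraically closed. The cokernel has a presentation matrix with boundedly many entries, all of bounded degree.

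By Ananyan and Hochster [AH, Corollary B], these entries lie in a subring $P'$ generated by a regular sequence of boundedly many forms of bounded degree. The polynomial ring is free over $P'$, so the minimal resolution of the cokernel is extended from $P'$. Since $P'$ has boundedly many variables, the classical degree bounds for syzygies bound the ranks and twists of this resolution.

The statements for the image and the kernel follow from the long exact sequences of Tor. $\square$

### 4.1. Three lemmas on filtered modules

Let $(Q,\mathfrak n,k)$ be a complete regular local ring, possibly of mixed characteristic. Then $P=\operatorname{gr}Q$ is a polynomial ring over $k$. Unless stated otherwise, $\operatorname{gr}$ refers to the $\mathfrak n$-adic filtration, and $\mathfrak n^j=Q$ for $j\le0$.

For finitely generated $Q$-modules $Z\subseteq F$ and $r\ge0$, define graded $P$-modules $K_r=K_r(Z,F)\subseteq\operatorname{gr}Z$ and $C_r$ by
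$$(K_r)_m=\frac{\mathfrak n^mZ\cap\mathfrak n^{m+r}F}{\mathfrak n^{m+1}Z\cap\mathfrak n^{m+r}F},\qquad
(C_r)_m=\frac{\mathfrak n^mF}{\mathfrak n^{m+1}F+(\mathfrak n^mF\cap\mathfrak n^{m-r+1}Z)}\qquad(m\ge0).$$
These are the pages of the spectral sequence of the filtered complex $Z\to F$.

**Lemma 4.2.** *If $K_r=0$, then the size of $\operatorname{gr}(F/Z)$ is bounded in terms of $r$ and the sizes of $\operatorname{gr}Z$ and $\operatorname{gr}F$.*

*Proof.* We have $K_0=\operatorname{gr}Z$ and $C_0=\operatorname{gr}F$. The inclusion $Z\subseteq F$ induces maps $(K_j)_m\to(C_j)_{m+j}$. Directly from the definitions, they fit into exact sequences
$$0\to K_{j+1}(-j)\to K_j(-j)\to C_j\to C_{j+1}\to0 .$$
Applying Lemma 4.1 $r$ times bounds the size of $C_r$.

If $K_r=0$, then $C_j=C_r$ for all $j\ge r$. Since $(C_j)_m=\operatorname{gr}(F/Z)_m$ for $j>m$, we get $C_r=\operatorname{gr}(F/Z)$. $\square$

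**Lemma 4.3.** *Suppose that $\operatorname{depth}F/Z>0$ and $\dim K_r(Z,F)\ge2$. For generic $x\in\mathfrak n$ we have $Z/xZ\subseteq F/xF$ and*
$$\dim K_r(Z/xZ,F/xF)\ge\dim K_r(Z,F)-1 .$$

*Proof.* Choose $x$ regular on $F/Z$, with initial form $x^*$ filter-regular on both $\operatorname{gr}Z$ and $(\operatorname{gr}Z)/K_r$. Consider
$$K_r/x^*K_r\to\operatorname{gr}Z/x^*\operatorname{gr}Z\to\operatorname{gr}(Z/xZ).$$
The first map is injective in large degrees, because $x^*$ is filter-regular on $(\operatorname{gr}Z)/K_r$. The second is bijective in large degrees: $x$ is superficial for $Z$, so $xZ\cap\mathfrak n^mZ=x\mathfrak n^{m-1}Z$ for large $m$. The image of the composite lies in $K_r(Z/xZ,F/xF)$. Since $\dim K_r/x^*K_r\ge\dim K_r-1\ge1$, the lemma follows. $\square$

Now write $\widehat A=Q/\mathfrak a$ with $\mathfrak a\subseteq\mathfrak n^2$. Let $F_\bullet$ be the minimal $Q$-free resolution of $\widehat A$. Put $Z_0=\widehat A$ and $Z_i=\operatorname{im}(F_i\to F_{i-1})$ for $i\ge1$.

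**Lemma 4.4.** *If $\operatorname{reg}G\le\rho$, then for all $i\ge1$ we have $\operatorname{rank}F_i\le\beta_i(G)$, and $K_r(Z_i,F_{i-1})=0$ for $r>\rho+i$.*

*Proof.* The minimal $P$-resolution of $G$ lifts to a filtered free resolution $F'_\bullet$ of $\widehat A$ (see [RS, §1]). Explicitly,
$$\operatorname{Fil}^mF'_i=\bigoplus_l\mathfrak n^{m-a_{il}}\varepsilon_{il},$$
where the $\varepsilon_{il}$ form a basis and the $a_{il}$ are the twists of the graded resolution. Thus $0\le a_{il}\le\rho+i$. By completeness, each $\operatorname{Fil}^mF'_\bullet$ resolves $\mathfrak m^m\widehat A$.

The complex $F_\bullet$ is a direct summand of $F'_\bullet$, which gives the rank bound.

An element of $Z_i\cap\mathfrak n^{m+r}F_{i-1}$ lies in $\operatorname{Fil}^{m+r}F'_{i-1}$. So it is the boundary of an element of $\operatorname{Fil}^{m+r}F'_i$. For $r>\rho+i$ this module is contained in $\mathfrak n^{m+1}F'_i$. Projecting to $F_\bullet$ gives $Z_i\cap\mathfrak n^{m+r}F_{i-1}\subseteq\mathfrak n^{m+1}Z_i$. $\square$

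### 4.2. Proof of Theorem A

In this proof, "bounded" means bounded in terms of $q$ and $c$. Put $n=\dim Q$ and $p=\operatorname{pd}_Q\widehat A=n-\operatorname{depth}A$. The bound for $\ell(A/\mathfrak m^2)$ in [RTV, Theorem 2.1] gives $n-d\le q-1$, and for $d=0$ this is obvious. Hence $p\le q+c-1$.

By Theorem E(1), there is $\rho(v)$ such that every local ring of embedding dimension at most $v$ and extended degree at most $q$ has a tangent cone of regularity at most $\rho(v)$. (In dimension zero the regularity is less than $q$.)

We may cut $A$ successively by up to $n-p$ generic elements. Each is a nonzerodivisor, lowers the embedding dimension by one, and does not increase $D$. The minimal resolution and the syzygy modules of the new ring are the reductions of $F_\bullet$ and of the $Z_i$.

Cut first to embedding dimension $p$. The resulting tangent cone has bounded embedding dimension and regularity, hence bounded Betti numbers. By Lemma 4.4, all the ranks of $F_\bullet$ are bounded.

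We now show by descending induction on $i$ that $\operatorname{gr}Z_i$ has bounded size. This holds for $Z_p\cong F_p$. Suppose that $1\le i\le p$ and that $\operatorname{gr}Z_i$ has size at most $b$. Put
$$v=\max(b+1,p),\qquad r=\rho(v)+p+1 .$$

*We claim that $K_r(Z_i,F_{i-1})=0$.* If $n\le v$, this is Lemma 4.4. Suppose that $n>v$ and $K_r\ne0$. Since $K_r$ is a nonzero submodule of $\operatorname{gr}Z_i$,
$$\dim K_r\ge\operatorname{depth}\operatorname{gr}Z_i\ge n-b\ge(n-v)+1 .$$
Cut by $n-v\le n-p$ generic elements. By Lemma 4.3, the module $K_r$ of the resulting ring has dimension at least one. But that ring has embedding dimension $v$, so its $K_r$ is zero by Lemma 4.4. This contradiction proves the claim.

Lemma 4.2 now bounds the size of $\operatorname{gr}(F_{i-1}/Z_i)=\operatorname{gr}Z_{i-1}$. After at most $p$ steps we reach $\operatorname{gr}Z_0=G$. This proves the main assertion, and (1) follows by taking $c=0$.

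For (2), let $\operatorname{hdeg}A\le q$. The case $d=0$ is trivial, and by [RTV, Proposition 3.1] we may assume $\operatorname{depth}A>0$. By definition,
$$\operatorname{hdeg}A=e+\sum_{i=0}^{d-1}\binom{d-1}{i}\operatorname{hdeg}\operatorname{Ext}^{n-i}_Q(\widehat A,Q).$$
If $d>q$, the binomial coefficients with $1\le i\le d-2$ are at least $q$. The corresponding Ext modules must vanish, so $\operatorname{depth}A\ge d-1$. Whether or not $d>q$, we thus have $d-\operatorname{depth}A\le q$, and the main assertion applies. $\square$

### 4.3. Proof of Theorem D

Use the notation of the proof of Theorem B, with $I=\mathfrak m$ and $v_1=1$. The module $N$ has rank $g$. In this proof, "bounded" means bounded in terms of $g$.

We first show that $N$ has bounded size. If $g=0$, then $N=0$, so assume $g\ge1$.

The $x_i$ are linearly independent modulo $\mathfrak m^2$. Hence $N_2\cong\mathfrak m^2\cap\Omega_1$ injects into $\Omega/P_+\Omega$. A basis of $N_2$ is therefore linearly independent over $P$, and $\dim_kN_2\le g$.

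Let $H=G/P_+G$. By (3), $\dim_kH_2\le g$. So $H_2=W^2$ for a subspace $W\subseteq H_1$ of dimension at most $2g$. By induction, $H_n=W^n$ for all $n\ge2$.

By the first part of Lemma 2.1, $y^gH_2=0$ for every $y\in H_1$. A monomial of degree greater than $2g(g-1)$ in a basis of $W$ is divisible by a $g$-th power. Hence $H_n=0$ for $n>2g^2$, and $\dim_kH_{\ge2}$ is bounded.

The $\mathfrak m$-adic filtration of $\mathfrak m^n/J\mathfrak m^{n-1}$ has factors that are quotients of $H_n,H_{n+1},\dots$. By (3), $N$ therefore has boundedly many generators, all of degree at most $2g^2$.

By (2), $N$ embeds in a finite sum of modules $P(-a)$ with $1\le a\le2g^2$. Since $N$ is torsion-free of rank $g$, its projection to a suitable $g$ of these summands is injective. So $N$ is the image of a map between free modules of bounded size. By Lemma 4.1, $N$ has bounded size.

The inclusions $\mathfrak m^{n+1}\subseteq\mathfrak m^n$ induce a $P$-linear map $u:N(1)\to N$ on $N\cong R/F$. The snake lemma gives an exact sequence
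$$0\to\ker u\to\Omega\to G\to\operatorname{coker}u\to0 .$$
The outer terms have bounded size by Lemma 4.1, and $\Omega\cong P\oplus P(-1)^{e-1}$. Thus $\operatorname{reg}G$ and $\operatorname{pd}_PG=d-\operatorname{depth}G$ are bounded. Taking Hilbert series gives the assertion about $h$-polynomials. $\square$

## 5. Examples

### 5.1. Proof of Theorem E(2)

The following rings generalize an example of Ozeki and Rossi [OR, Theorem 5.2]. The idea of encoding an arbitrary ideal in a ring with good properties is as in [MP].

Let $\mathfrak b=(f_1,\dots,f_m)\subseteq P=k[x_1,\dots,x_d]$, where $f_i$ is a form of degree $\delta_i\ge1$. Let $S=k[[x_1,\dots,x_d]]$, with maximal ideal $\mathfrak n$, and put
$$A=S[v,y_1,\dots,y_m]\big/\big(v^2,\ vy_i,\ y_iy_j\ (i\ne j),\ y_i^{\delta_i+2}-f_iv\big).$$
The relations form a monic Gröbner basis over $S$. So $A$ is $S$-free on $1$, $v$ and the $y_i^a$ with $1\le a\le\delta_i+1$. The elements $v$ and $y_i$ are nilpotent. Hence $A$ is a Cohen–Macaulay local ring of dimension $d$, the ideal $\mathfrak nA$ is a reduction of $\mathfrak m$, and
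$$e(A)=2+\sum_i(\delta_i+1).$$

Every monomial in $x,y,v$ is an $S$-multiple of a single basis element. So $\mathfrak m^n$ decomposes along the basis. Its $v$-component is
$$\mathfrak n^{n-1}+\sum_i\mathfrak n^{n-\delta_i-2}f_i=\mathfrak n^{n-1}+(\mathfrak bS\cap\mathfrak n^{n-2}).$$
The corresponding $P$-summand of $G$ is $\mathfrak b(-2)\oplus(P/\mathfrak b)(-1)$. Therefore
$$\operatorname{reg}G\ge\operatorname{reg}\mathfrak b+2,\qquad d-\operatorname{depth}G\ge\operatorname{pd}P/\mathfrak b. \tag{8}$$

We use the Mayr–Meyer ideals, in the homogeneous form of [BS]. There is an absolute constant $C$ with the following property. For all $j\ge1$ and $\delta\ge2$, some ideal in at most $Cj$ variables, generated by at most $Cj$ forms of degree at most $C\delta$, has regularity at least $\delta^{2^j}$.

Take $j=\lfloor d/C\rfloor$, adding unused variables if necessary. Then $e(A)\le C'd\delta$ for an absolute constant $C'$. Given $e\ge d^2$, take $\delta=\lfloor e/(C'd)\rfloor$, which is at least $e^{1/3}$ for large $d$. Then $e(A)\le e$ and $\operatorname{reg}G\ge e^{2^j/3}$. $\square$

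**Remark.** Taking $\delta=2$ shows that the regularity bound in Theorem A(1) must grow at least doubly exponentially in $e$. In particular, no polynomial in $e$ and $d$ bounds $\operatorname{reg}G$. Also, by (8), Theorem A(1) implies Stillman's conjecture, so an input as strong as [AH] cannot be avoided.

### 5.2. Proof of Theorem F

Put $n=d-1$, $M=2n+4$ and $P=k[x,a_0,\dots,a_{n-1}]$. Let
$$C=P[t,\zeta]/(t^M,\ t^2\zeta,\ \zeta^2),\qquad\deg t=\deg\zeta=0 .$$
Define
$$y=xt,\qquad z=\zeta+\sum_{l=0}^{n-1}a_lt^{n+2+l},\qquad v_j=x^2t^j\quad(j\ge2).$$
Then $z^2=0$, and $v_j=0$ for $j\ge M$. The module $V=\bigoplus_{j=2}^{M-1}Pv_j$ is an ideal of $C$ containing $y^2$. Hence
$$B=P\oplus Py\oplus Pz\oplus Pyz\oplus V$$
is a subring of $C$. The sum is direct because its $M+2$ generators span $C\otimes_P\operatorname{Frac}P$, which has dimension $M+2$.

The relations defining $C$ are monomial, so we may regrade it by setting $\deg\zeta=1$, keeping $\deg t=0$. We use this grading from now on. Then $B$ is graded, with $B_0=k$, $\deg y=\deg z=1$ and $\deg v_j=2$.

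Let $A$ be the localization of $B$ at $B_+$. As $B$ is $P$-free and $y,z,v_j$ are nilpotent, $A$ is Cohen–Macaulay of dimension $d$ and multiplicity $e=M+2$.

Let $B'=k[B_1]=P[y,z]$ and $U=B/B'$. Since $B_j=P_{j-2}B_2$ for $j\ge2$, we have $(B_+)^i=B'_i\oplus B_{\ge i+1}$ for $i\ge1$. So, as graded $P$-modules,
$$G\cong B'\oplus U(1).$$
The module $U$ is the quotient of $V$ by the $P$-span of the elements
$$y^j=x^{j-2}v_j,\qquad y^jz=x^{j-2}\sum_{l=0}^{n-1}a_lv_{j+n+2+l}\qquad(j\ge2). \tag{9}$$
In particular, $\dim_kG_1=\dim_kB_1+\dim_kU_2=(d+2)+(M-3)$. Thus $h=M-1$ and $e=h+3$.

We show that $\eta=x^{M-4}v_{M-1}$ is a nonzero socle element of $U$. It is nonzero because
$$U/(a_0,\dots,a_{n-1})U=\bigoplus_{j=2}^{M-1}\big(k[x]/(x^{j-2})\big)v_j .$$
The first relations in (9) give $x\eta=0$, and $x^{M-4}v_j=0$ for $j\le M-2$.

For $0\le i\le n-1$, take the second relation in (9) with $j=n+1-i$, and multiply it by $x^{M-2-j}$. In $U$ this gives
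$$0=x^{M-4}\sum_{l\le i}a_lv_{M-1-i+l}=a_i\eta .$$
Hence $P_+\eta=0$. Since $G$ is finite over $P$, we conclude that $\operatorname{depth}G=0$. $\square$
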